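\documentclass[leqno,10pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\numberwithin{table}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setting}[theorem]{Setting}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}^1\mathbb{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cM}{\mathcal{M}}

\begin{document}
\title{Compact Clifford--Klein forms\\ without geometric fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
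A standard compact Clifford--Klein form $\Gamma\backslash G/H$ is fibered by
translates of the compact subspace $K/(K\cap H)$. The geometric fibration
conjecture asserts that every compact Clifford--Klein form of a reductive
homogeneous space has such a fibration. We disprove it for the following
group manifolds:
\begin{enumerate}
\item[(A)] the irreducible symmetric spaces $SU(2,1)$ and $SU(3,1)$;
\item[(B)] $SO_0(n,1)\times SU(1,1)$ and $SU(n,1)\times SU(1,1)$, for all $n\ge2$.
\end{enumerate}
The counterexamples are continuous deformations of standard forms, and their
finite coverings are again counterexamples. In case (A) there is not even a
continuous geometric fibration, this failure is stable under small deformations,
and $\Gamma$ can be taken to be Zariski dense.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $X=G/H$ be a reductive homogeneous space with $G$ and $H$ connected, and let
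$K$ be a maximal compact subgroup of $G$ such that $K\cap H$ is maximal compact
in $H$. Then $X$ retracts onto the compact submanifold $F=K/(K\cap H)$.
Consider two properties of a torsion-free discrete subgroup $\Gamma$ of $G$:
\begin{enumerate}
\item[(I)] (dynamics) $\Gamma$ acts properly discontinuously and cocompactly on
$X$, that is, $\Gamma\backslash X$ is a \emph{compact Clifford--Klein form};
\item[(II)] (geometry) $\Gamma\backslash X$ is a smooth fiber bundle over a closed
aspherical manifold, and its fibers lift to translates $gF$ with $g\in G$.
\end{enumerate}

The model for (II) comes from hidden symmetry in the sense of Kobayashi
\cite{K89,K17}. Suppose that a reductive subgroup $G'$ of $G$ acts properly and
transitively on $X$, and that $\Gamma$ is a cocompact lattice of $G'$. Then there
is a fibration
\begin{equation}\label{eqn:FXY}
F\to\Gamma\backslash X\to\Gamma\backslash Y,
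\end{equation}
where $Y$ is the Riemannian symmetric space of $G'$. Spectral analysis on the
non-Riemannian space $\Gamma\backslash X$ is carried out in \cite{K17,KK} by
expanding functions along the fibers of \eqref{eqn:FXY}. Many of these
\emph{standard} forms can be deformed until the group $G'$ disappears
\cite{K98,Salein}, and one would like to know whether the fibration survives.
The following conjecture goes back to Tholozan \cite[Section 8]{Th}; see also
\cite{MST,KMT}.

\begin{conjecture}[geometric fibration conjecture]\label{conj:main}
{\rm (I)} implies {\rm (II)}.
\end{conjecture}

The conjecture is known for standard forms, and for all compact forms of two
families that have a rich deformation theory:
\begin{enumerate}
\item[$\bullet$] the group manifolds $SO_0(n,1)$, which include the
three-dimensional anti-de Sitter space (Kassel \cite{Kas},
Gu\'eritaud--Kassel \cite{GK});
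\item[$\bullet$] the spaces $SO(2n,2)/U(n,1)$
(Monclair--Schlenker--Tholozan \cite{MST} together with Kassel--Tholozan \cite{KT}).
\end{enumerate}
Moreover, (II) forces the normal bundle of $F$ to be trivial, and
Kassel--Morita--Tholozan \cite{KMT} have deduced from (I) alone that its sphere
bundle is fiber-homotopically trivial.

We prove that Conjecture \ref{conj:main} is false. It fails
\begin{enumerate}
\item[(A)] for the group manifolds $SU(2,1)$ and $SU(3,1)$, on a nonempty open
subset of the deformation space, even if the fibration is only required to be
continuous (Theorem \ref{thm:A});
\item[(B)] for two infinite families of group manifolds, the smallest of which
is locally the product of two three-dimensional anti-de Sitter spaces
(Theorem \ref{thm:B}).
\end{enumerate}
In both cases the failure persists in every finite covering.

For a group manifold of real rank one, (I) holds when an equivariant self-map of
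$Y$ shrinks \emph{large} distances, while (II) requires one that shrinks
\emph{all} distances. For real hyperbolic space, the passage from the first
property to the second is made in \cite{GK} by the Kirszbraun--Valentine extension
theorem. Such extension theorems need the curvature of the source to be at least
that of the target \cite{LS}. Our starting point is the following.

\begin{observation}\label{obs:curv}
Complex hyperbolic space of complex dimension at least two contains totally
geodesic planes of curvature $-4$ and of curvature $-1$. A self-map may factor
through a map from a plane of the first kind to a plane of the second kind.
\end{observation}

Section \ref{sec:gen} fixes the setting and states the theorems. In Section
\ref{sec:net} we construct a Fuchsian group with actions on these two planes for
which large distances are shrunk, but a balanced trivalent graph is stretched.
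In Section \ref{sec:ball} we transfer this example to lattices of Deligne and
Mostow by a holomorphic retraction. The argument runs as follows:
\begin{alignat*}{3}
&\text{large distances are shrunk}\quad&&\Longrightarrow\quad\text{(I) holds}
&&\quad\text{(Fact \ref{fact:cocpt} and Lemma \ref{lem:dom})},\\
&\text{a balanced graph is stretched}\quad&&\Longrightarrow\quad\text{(II) fails}
&&\quad\text{(Propositions \ref{prop:net} and \ref{prop:contr})}.
\end{alignat*}
Section \ref{sec:prod} treats (B). There a fibration need not give a contraction
for any fixed metric, and we obtain the obstruction by integrating a Jacobian.

\section{Geometric fibrations of group manifolds}\label{sec:gen}

In this section we describe the translates of $F$ in a group manifold, and
formulate the main results.

\subsection{Group manifolds and their compact subspaces}

\begin{setting}\label{set:group}
Let $G_0$ be a connected semisimple linear Lie group without compact factors,
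$K_0$ a maximal compact subgroup, and $Y=G_0/K_0$ the Riemannian symmetric space,
with base point $o$ and distance $d$. We set $G=G_0\times G_0$ and
$K=K_0\times K_0$, and let $H$ be the diagonal subgroup. We identify $X=G/H$ with
$G_0$, on which $G$ acts by $(g_1,g_2)\cdot x=g_1xg_2^{-1}$.
\end{setting}

Here $F=K_0$. Its translates are parametrized by $G/K=Y\times Y$, and are given by
\begin{equation}\label{eqn:F}
F(p,q):=\{x\in G_0: xq=p\}.
\end{equation}

We normalize the curvature of $Y$ to be $-1$ for $SO_0(n,1)$, and its holomorphic
sectional curvature to be $-4$ for $SU(n,1)$. For $n\ge2$, both spaces then contain
a totally geodesic plane of curvature $-1$. We write $D$ for the symmetric space of
$SU(1,1)$, which is the hyperbolic plane \emph{of curvature $-4$}.

\begin{definition}\label{def:fib}
Let $k\in\{0,1\}$. A \emph{geometric fibration of class $C^k$} is a $C^k$ map
$\pi:X\to Y\times Y$ such that $\pi^{-1}(m)=F(m)$ for every $m\in\cM:=\pi(X)$.
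A subgroup of $G$ \emph{preserves} the fibration if $\pi$ is equivariant under it.
\end{definition}

\begin{remark}\label{rem:fol}
Any $C^k$ foliation of $X$ by translates of $F$ is a geometric fibration in this
sense. We have to check that the parameter of the leaf is a $C^k$ function.
The group $K_0$ is connected and fixes no nonzero tangent vector at $o$. Hence any
plaque of a leaf $F(m)$ contains points $x_1,\dots,x_N$ such that the smooth convex
function
\[
(p,q)\mapsto\sum_i d(p,x_iq)^2
\]
has a nondegenerate minimum at $m$. Move the $x_i$ to nearby leaves along local
transversals. By the implicit function theorem the minimum point is a $C^k$
function of the leaf, and it is the parameter of that leaf.

Thus (II) implies that $\Gamma$ preserves a geometric fibration of class $C^1$.
\end{remark}

\subsection{Preliminaries on proper actions}

From now on, $\Gamma$ denotes a torsion-free cocompact lattice of $G_0$. For
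$\rho\in\Hom(\Gamma,G_0)$ we consider the discrete subgroup
\[
\Gamma_\rho:=\{(\gamma,\rho(\gamma)):\gamma\in\Gamma\}\subset G.
\]
The trivial homomorphism gives the standard form $\Gamma\backslash G_0$.
The cohomological dimension of $\Gamma$ equals $\dim Y$, so Kobayashi's
cocompactness criterion reads as follows.

\begin{fact}[{\cite[Corollary 5.5]{K89}}]\label{fact:cocpt}
If $\Gamma_\rho$ acts properly on $X$, then $\Gamma_\rho\backslash X$ is a compact
Clifford--Klein form.
\end{fact}

We say that $\rho$ is \emph{dominated} if there are constants $0\le c<1$ and
$C\ge0$ such that
\begin{equation}\label{eqn:dom}
d(o,\rho(\gamma)o)\le c\,d(o,\gamma o)+C\qquad\text{for all }\gamma\in\Gamma.
\end{equation}
The next lemma is well known ({\it cf.} \cite{K98,Salein,GGKW}).

\begin{lemma}\label{lem:dom}
\begin{enumerate}
\item[{\rm(1)}] If $\rho$ is dominated, then $\Gamma_\rho$ acts properly on $X$.
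\item[{\rm(2)}] The dominated homomorphisms form an open subset of $\Hom(\Gamma,G_0)$.
\item[{\rm(3)}] Let $(\rho_t)_{t\in I}$ be a smooth family over an interval $I$,
such that the resulting action of $\Gamma$ on $X\times I$ is proper. Then the
manifolds $\Gamma_{\rho_t}\backslash X$ are all diffeomorphic. The hypothesis is
satisfied if \eqref{eqn:dom} holds with constants independent of $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose that $x$ and $\gamma x\rho(\gamma)^{-1}$ both move $o$ by at most $R$.
The triangle inequality gives
\begin{equation}\label{eqn:return}
|d(o,\gamma o)-d(o,\rho(\gamma)o)|\le 2R.
\end{equation}
By \eqref{eqn:dom} we get $d(o,\gamma o)\le(2R+C)/(1-c)$, which leaves finitely
many $\gamma$.

(2) Let $\delta$ be the diameter of $\Gamma\backslash Y$. Fix $c'\in(c,1)$ and
$R>0$ such that $c(R+2\delta)+C<c'R$. The set
$S=\{\gamma:d(o,\gamma o)\le R+2\delta\}$ is finite, so
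$d(o,\rho'(\gamma)o)<c'R$ for all $\gamma\in S$ and all $\rho'$ near $\rho$.
Cutting the segment $[o,\gamma o]$ into pieces of length at most $R$, we write any
$\gamma\in\Gamma$ as a product of at most $d(o,\gamma o)/R+1$ elements of $S$.
Hence $d(o,\rho'(\gamma)o)\le c'd(o,\gamma o)+c'R$.

(3) By Fact \ref{fact:cocpt}, the submersion $\Gamma\backslash(X\times I)\to I$ has
compact connected fibers. It is therefore proper, and locally trivial by
Ehresmann's theorem. The last assertion follows from the proof of (1).
\end{proof}

\subsection{Main theorems}

\begin{theorem}\label{thm:A}
Suppose $G_0=SU(n,1)$ with $n=2$ or $3$ in Setting \ref{set:group}. There exist a
torsion-free cocompact lattice $\Gamma$ of $G_0$, numbers $0<r<t_*$, and a smooth
family $\rho_t\in\Hom(\Gamma,G_0)$ $(t\in\R)$ with $\rho_0$ trivial, which have the
following properties.
\begin{enumerate}
\item[{\rm(1)}] For $|t|<t_*$, the quotient $\Gamma_{\rho_t}\backslash X$ is a
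compact Clifford--Klein form, diffeomorphic to $\Gamma\backslash G_0$.
\item[{\rm(2)}] Let $r<t<t_*$. For every $\rho$ in some neighborhood of $\rho_t$ in
$\Hom(\Gamma,G_0)$, the quotient $\Gamma_\rho\backslash X$ is a compact
Clifford--Klein form, and no finite-index subgroup of $\Gamma_\rho$ preserves a
geometric fibration of class $C^0$.
\item[{\rm(3)}] In {\rm(2)}, one can choose $\rho$ so that $\Gamma_\rho$ is
Zariski dense in $G$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:B}
Suppose $G_0=G_1\times SU(1,1)$ in Setting \ref{set:group}, where $G_1$ is
$SO_0(n,1)$ or $SU(n,1)$ with $n\ge2$. There exist a torsion-free cocompact lattice
$\Gamma$ of $G_0$ and $\rho\in\Hom(\Gamma,G_0)$ with the following properties.
\begin{enumerate}
\item[{\rm(1)}] The quotient $\Gamma_\rho\backslash X$ is a compact Clifford--Klein
form. It is joined to $\Gamma\backslash G_0$ by a smooth path of compact
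Clifford--Klein forms, all of which are diffeomorphic.
\item[{\rm(2)}] No finite-index subgroup of $\Gamma_\rho$ preserves a geometric
fibration of class $C^1$.
\end{enumerate}
\end{theorem}

By Remark \ref{rem:fol}, each theorem disproves Conjecture \ref{conj:main}.

\subsection{Perspectives of Theorems \ref{thm:A} and \ref{thm:B}}

Table \ref{table:status} compares the two theorems with the known cases.

\begin{table}[h]
\centering
\caption{Conjecture \ref{conj:main} for some symmetric spaces ($n\ge2$)}
\label{table:status}
\medskip
\begin{tabular}{l|c|l}
$X$ & conjecture & reference\\ \hline
$SO_0(n,1)$ & true & \cite{Kas,GK}\\
$SO(2n,2)/U(n,1)$ & true & \cite{MST,KT}\\
$SU(2,1)$, \ $SU(3,1)$ & false & Theorem \ref{thm:A}\\
$SO_0(n,1)\times SU(1,1)$, \ $SU(n,1)\times SU(1,1)$ & false & Theorem \ref{thm:B}
\end{tabular}
\end{table}

\begin{remark}
\begin{enumerate}
\item[(1)] The fibration \eqref{eqn:FXY} can break down along a deformation strictly
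before the action ceases to be proper. Hence expansion along translates of $F$, as
in \cite{K17,KK}, is not available on the whole deformation component of a standard
form.
\item[(2)] The conjecture can hold for two spaces and fail for their product, as the
example $SO_0(n,1)\times SU(1,1)$ shows.
\item[(3)] Our manifolds are smooth $K_0$-bundles over $\Gamma\backslash Y$. They do
not contradict the weaker version of Conjecture \ref{conj:main} in which the fibers
are only required to be diffeomorphic to $F$. We do not decide Conjecture
\ref{conj:main} for simple $G$, or for the group manifold $SU(n,1)$ with $n\ge4$.
Kobayashi's conjecture, that a space with a compact form has a standard compact
form, is not affected.
\end{enumerate}
\end{remark}

\section{Taut nets and reflection groups}\label{sec:net}

Throughout this section, $G_1$ is $SO_0(n,1)$ or $SU(n,1)$ with $n\ge2$, and $Y_1$
is its symmetric space, with base point $o$.

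\subsection{An obstruction to equivariant contractions}

\begin{definition}\label{def:net}
Let a group $\Lambda$ act on $D$ by isometries, and let $\psi\in\Hom(\Lambda,G_1)$.
A \emph{taut net} for $(\Lambda,\psi)$ consists of
\begin{enumerate}
\item[$\bullet$] a simplicial metric tree $\cT$ on which $\Lambda$ acts freely by
isometries, with a finite graph as quotient;
\item[$\bullet$] an equivariant map $\iota:\cT\to D$ which is isometric on each edge;
\item[$\bullet$] a $\psi$-equivariant map $\sigma:\cT\to Y_1$ which traverses each
edge $e$ as a geodesic of constant speed $v_e>1$;
\item[$\bullet$] $\Lambda$-invariant weights $\kappa_e>0$ such that, at every vertex $z$,
\begin{equation}\label{eqn:bal}
\sum_{e\ni z}\kappa_e\,\tau_e(z)=0.
\end{equation}
\end{enumerate}
Here $\tau_e$ is the unit tangent vector of $\sigma$ along the oriented edge $e$,
and the edges in \eqref{eqn:bal} are oriented away from $z$.
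\end{definition}

A taut net for $\Lambda$ is also a taut net for every subgroup of finite index.

For a point $u$ of an oriented edge $e$ and for $q\in Y_1$, we set
\begin{equation}\label{eqn:alpha}
\alpha_e(u,q):=\bigl\langle\exp_{\sigma(u)}^{-1}q,\ \tau_e(u)\bigr\rangle .
\end{equation}

\begin{lemma}\label{lem:alpha}
The function $\alpha_e$ is smooth and has the following properties.
\begin{enumerate}
\item[{\rm(1)}] It is $1$-Lipschitz in $q$.
\item[{\rm(2)}] $\partial_u\alpha_e\le-v_e$, where $\partial_u$ is the derivative
with respect to arclength on $e$.
\item[{\rm(3)}] For any $\psi$-equivariant map $h:\cT\to Y_1$, we have
\[
\sum_e\kappa_e\bigl(\alpha_e(e^+,h(e^+))-\alpha_e(e^-,h(e^-))\bigr)=0 .
\]
Here $e$ runs over representatives of the edges modulo $\Lambda$, each oriented from
$e^-$ to $e^+$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $Y_1$ has nonpositive curvature, $\exp_y^{-1}$ is $1$-Lipschitz. This gives (1).
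The vector field $y\mapsto\exp_y^{-1}q$ is minus the gradient of $\frac12d(y,q)^2$,
and the Hessian of this function is bounded below by the metric. As $\tau_e$ is
parallel along $\sigma$, we get (2).

Reversing $e$ changes the sign of $\alpha_e$. Hence the contribution of a vertex $z$
to the sum in (3) is
$-\langle\exp_{\sigma(z)}^{-1}h(z),\sum_{e\ni z}\kappa_e\tau_e(z)\rangle$, which
vanishes by \eqref{eqn:bal}.
\end{proof}

\begin{proposition}\label{prop:net}
If $(\Lambda,\psi)$ has a taut net, then no $\psi$-equivariant map $f:D\to Y_1$ is
$1$-Lipschitz.
\end{proposition}

\begin{proof}
Suppose that $f$ is $1$-Lipschitz, and put $h=f\circ\iota$. By Lemma \ref{lem:alpha}
(1) and (2), the term of $e$ in Lemma \ref{lem:alpha} (3) is at most
$\kappa_e(1-v_e)|e|$, where $|e|$ is the length of $e$. All the terms are then
negative, a contradiction.
\end{proof}

\subsection{A family of representations of a Fuchsian group}

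Let $\Delta$ be the orientation-preserving triangle group of type $(4,4,4)$ acting
on $D$, and let $x_0$ be a vertex of its triangular tiling.

\begin{theorem}\label{thm:C}
There exist subgroups $\Lambda\subset\Pi\subset\Delta$, numbers $0<r<t_*$, and a
smooth family $\psi_t\in\Hom(\Pi,G_1)$ $(t\in\R)$ with $\psi_0$ trivial, which have
the following properties.
\begin{enumerate}
\item[{\rm(1)}] $\Pi$ has finite index in $\Delta$, and $\Lambda$ is free of rank two.
All the $\psi_t$ factor through a retraction $\varepsilon:\Pi\to\Lambda$.
\item[{\rm(2)}] For every $T\in(0,t_*)$ there are $c\in(0,1)$ and $C>0$ such that
\[
d(o,\psi_t(w)o)\le c\,d(x_0,wx_0)+C\qquad\text{for all $w\in\Pi$ and $|t|\le T$.}
\]
\item[{\rm(3)}] Let $t>r$, and let $\Lambda'$ have finite index in $\Lambda$. Then
$(\Lambda',\psi)$ has a taut net for every $\psi$ in some neighborhood of
$\psi_t|_{\Lambda'}$ in $\Hom(\Lambda',G_1)$.
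\end{enumerate}
\end{theorem}

\begin{remark}
Maximally stretched sets that are not laminations occur in \cite{GK} for maps between
real hyperbolic spaces. There they occur only when the best Lipschitz constant is at
most one. Observation \ref{obs:curv} moves this phenomenon across the threshold for
properness. The polygon below is obtained by the method of Scott \cite{Scott}.
Deformations of right-angled reflection groups were used to construct proper actions
by Danciger--Gu\'eritaud--Kassel \cite{DGK}.
\end{remark}

\subsection{Proof of Theorem \ref{thm:C}}

We begin with three geodesics in $D$. The eight triangles around $x_0$ form a regular
right-angled octagon. The reflections in its sides generate a subgroup of finite index
in the full reflection group of the triangle. The edges of the resulting octagonal
tiling line up into complete geodesics, which we call \emph{walls}. The rotation about
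$x_0$ through $\pi/4$ permutes the walls.

Choose a wall $L_1$ whose distance $r$ from $x_0$ satisfies
\begin{equation}\label{eqn:r}
\cosh 2r>1+\sqrt2 .
\end{equation}
Let $L_2$ and $L_3$ be its images under the rotations about $x_0$ through $\pm3\pi/4$.
The perpendiculars from $x_0$ to $L_i$ and $L_j$ form the angles
\[
\varphi_{12}=\varphi_{13}=\tfrac{3\pi}4,\qquad\varphi_{23}=\tfrac\pi2 .
\]
We set $s_{ij}:=\sin(\varphi_{ij}/2)\in[1/\sqrt2,1)$ for $i\ne j$. Since
$s_{ij}\cosh2r>1$, the three walls are pairwise ultraparallel. The formula for a
Lambert quadrilateral in curvature $-4$ shows that $a_{ij}:=d(L_i,L_j)$ is given by
\begin{equation}\label{eqn:a}
\cosh a_{ij}=s_{ij}\cosh 2r .
\end{equation}

Next we take three points of $Y_1$. Fix a totally geodesic plane of curvature $-1$
through $o$. Choose unit vectors $u_1,u_2,u_3$ tangent to it at $o$, with mutual angles
$\varphi_{ij}$, and set $q_i=\exp_o(tu_i)$. By the law of cosines,
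$b_{ij}(t):=d(q_i,q_j)$ is given by
\begin{equation}\label{eqn:b}
\cosh b_{ij}(t)=1+s_{ij}^2(\cosh2t-1).
\end{equation}
From \eqref{eqn:r}--\eqref{eqn:b} we obtain
\[
\cosh a_{ij}-\cosh b_{ij}(r)=s_{ij}(1-s_{ij})\Bigl(\cosh2r-1-\frac1{s_{ij}}\Bigr)>0 .
\]
Hence there is $t_*>r$ such that
\begin{equation}\label{eqn:key}
b_{ij}(t)<a_{ij}\qquad\text{for all $i\ne j$ and $|t|<t_*$.}
\end{equation}
This is the step at which the difference of curvatures is used.

\medskip\noindent
\emph{Proof of\/ {\rm(1)}.}
Let $B$ be the closed disc of radius $r$ about $x_0$. Let $P$ be the intersection of
all closed half-planes that contain $B$ and are bounded by a wall. Each ray from $x_0$
crosses infinitely many walls transversally, whereas only finitely many walls meet $B$.
By compactness of the circle of directions at $x_0$, the set $P$ is bounded. Thus $P$
is a convex union of finitely many octagons, and so it is a right-angled polygon.
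It has a side on each $L_i$, because one of its octagons contains the point
$B\cap L_i$.

Let $W$ be the group generated by the reflections in the sides of $P$, and let
$w_i\in W$ be the reflection in $L_i$. The defining relations of $W$ say that the
generators are involutions, and that the generators of adjacent sides commute. As the
$L_i$ are disjoint, the subgroup $W_0=\langle w_1,w_2,w_3\rangle$ is the free product
of three groups of order two. Sending all the other generators to the identity defines
a retraction $\varepsilon:W\to W_0$.

Let $\Lambda\subset W_0$ be the subgroup of words of even length, which is free of rank
two. We set $\Pi:=\Delta\cap\varepsilon^{-1}(\Lambda)$. This group contains $\Lambda$
and has finite index in $\Delta$.

Regard $q_i$ as a negative line in $\R^{n,1}$ or $\C^{n,1}$. Let $R_i$ be the linear
involution which is $-1$ on this line and $+1$ on its orthogonal complement. It is an
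isometry of $Y_1$ fixing $q_i$. We define $\psi_t$ on $W$ as the composite of
$\varepsilon$ with the homomorphism $w_i\mapsto R_i$. At $t=0$ the three $R_i$
coincide, so $\psi_0$ is trivial on $\Pi$. By continuity in $t$, and since
$\det R_i=-1$, we have $\psi_t(\Pi)\subset G_1$.

\medskip\noindent
\emph{Proof of\/ {\rm(2)}.}
Put $c:=\max_{i\ne j}b_{ij}(T)/a_{ij}$. Then $c<1$ by \eqref{eqn:key}. With the
convention $a_{ii}=b_{ii}=0$, we have $b_{ij}(t)\le c\,a_{ij}$ for all $i,j$ and
$|t|\le T$.

Given $w\in W$, join $x_0$ to $wx_0$ by a path of length at most $d(x_0,wx_0)+1$ which
avoids the vertices of the tiling $W\cdot P$ and is transverse to its sides. The sides
that the path crosses spell $w$ as a word in the generators of $W$. Let
$w_{i_1},\dots,w_{i_N}$ be the letters of this word that belong to $\{w_1,w_2,w_3\}$,
in order. Then $\psi_t(w)=R_{i_1}\cdots R_{i_N}$, and we may assume $N\ge1$.
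When the path is folded into $P$, it visits $L_{i_1},\dots,L_{i_N}$ in this order.
Therefore
\[
\sum_{k=1}^{N-1}a_{i_ki_{k+1}}\le d(x_0,wx_0)+1 .
\]
In $Y_1$, consider the points
\[
y_k:=R_{i_1}\cdots R_{i_{k-1}}q_{i_k}=R_{i_1}\cdots R_{i_k}q_{i_k}\qquad(1\le k\le N).
\]
They satisfy $d(y_k,y_{k+1})=b_{i_ki_{k+1}}(t)$ and $d(o,y_1)=d(y_N,\psi_t(w)o)=|t|$.
The triangle inequality yields
\[
d(o,\psi_t(w)o)\le c\,\bigl(d(x_0,wx_0)+1\bigr)+2T .
\]

\medskip\noindent
\emph{Proof of\/ {\rm(3)}.}
Let $\cT$ be the trivalent tree with vertex set $W_0$ and edges $\{w,ww_i\}$, each of
length $2r$. The group $\Lambda$ acts freely on $\cT$, and the quotient has two vertices
and three edges. We define $\iota(w)=wx_0$ and $\sigma(w)=\psi_t(w)o$ on vertices, and
extend both maps geodesically. Since $d(x_0,w_ix_0)=2r$, the map $\iota$ is isometric
on edges. Since $R_io=\exp_o(2tu_i)$, the map $\sigma$ has speed $t/r>1$. The balancing
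condition \eqref{eqn:bal} follows from
\[
\sqrt2\,u_1+u_2+u_3=0,
\]
if we give weight $\sqrt2$ to the edges $\{w,ww_1\}$ and weight $1$ to the others.
Thus we have a taut net for $(\Lambda,\psi_t)$.

Now let $\psi\in\Hom(\Lambda',G_1)$. Choose representatives for the $k$ orbits of
$\Lambda'$ on the vertices. This identifies the set of $\psi$-equivariant maps $h$ from
the vertices to $Y_1$ with $Y_1^k$. On this manifold we consider the smooth function
\[
E_\psi(h):=\sum_{e\bmod\Lambda'}\kappa_e\,d(h(e^-),h(e^+))^2 .
\]
For $\psi=\psi_t$, the map $\sigma$ is a critical point by \eqref{eqn:bal}, since all
its edges have the same length.

This critical point is nondegenerate. Indeed, each summand is convex, so a null vector
of the Hessian is a null vector for each summand. As $Y_1$ has negative curvature, the
second variation formula shows that its component at a vertex is proportional to each
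of the three vectors $\tau_e$ there. Hence it is zero.

By the implicit function theorem, $E_\psi$ has a critical point $h_\psi$ near $\sigma$
for all $\psi$ near $\psi_t|_{\Lambda'}$. The geodesic extension of $h_\psi$ still has
speed greater than one on every edge. It satisfies \eqref{eqn:bal} for the weights
$\kappa_e\,d(h_\psi(e^-),h_\psi(e^+))$. This completes the proof of Theorem
\ref{thm:C}. \qed

\section{The group manifolds $SU(2,1)$ and $SU(3,1)$}\label{sec:ball}

In this section $G_0=SU(n,1)$, and $Y$ is the unit ball of $\C^n$.

\subsection{From fibrations to contractions}

Gu\'eritaud and Kassel \cite{GK} construct a geometric fibration from an equivariant
contraction. We need the converse, for fibrations that are merely continuous.

\begin{proposition}\label{prop:contr}
Suppose that $\rho\in\Hom(\Gamma,G_0)$ is dominated, and that $\Gamma_\rho$ preserves a
geometric fibration $\pi$ of class $C^0$. Then there is a $\rho$-equivariant map
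$f:Y\to Y$ such that $d(f(p),f(p'))<d(p,p')$ whenever $p\ne p'$.
\end{proposition}

\begin{proof}
For $m=(p,q)$ and $m'=(p',q')$ in $Y\times Y$, put
\[
\delta(m,m'):=d(p,p')-d(q,q').
\]
The group $G_0$ is transitive on ordered pairs of points at a given distance. By
\eqref{eqn:F}, the sets $F(m)$ and $F(m')$ therefore meet if and only if
$\delta(m,m')=0$.

Let $m\in\cM=\pi(X)$. The continuous function $x\mapsto\delta(m,\pi(x))$ has no zero on
$X\setminus F(m)$. This set is connected, because $F(m)$ has codimension $2n$. Hence the
sign of $\delta(m,m')$ is the same for all $m'\in\cM\setminus\{m\}$. The sign is
positive, as we see from \eqref{eqn:dom} by taking $m'=(\gamma p,\rho(\gamma)q)$ with
$d(o,\gamma o)$ large. Thus $\cM$ is the graph of an equivariant map $f:U\to Y$ which
strictly decreases distances, where $U\subset Y$ is the first projection of $\cM$.

It remains to prove $U=Y$. By Fact \ref{fact:cocpt} and Lemma \ref{lem:dom}, the set $U$
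is the union of the $\Gamma$-translates of a compact set. So it is closed.

To see that $U$ is open, take $x\in X$ and write $\pi(x)=(p_0,q_0)$. For $y\in Y$, let
$g_y\in G_0$ be the transvection that takes $p_0$ to $y$ along the geodesic between them.
For $z=p_0$, the map $y\mapsto g_yz$ is the identity. Hence there is a neighborhood $V$
of $p_0$ such that $y\mapsto g_yz$ is injective on $V$ for every $z\in V$.

Write $\pi(g_yx)=(p(y),q(y))$, and suppose that $p(y)=p(y')$ for $y,y'$ close to $p_0$.
Then $q(y)=q(y')$, because $\cM$ is a graph. The point $z=x\,q(y)$ lies in $V$ and
satisfies $g_yz=p(y)=g_{y'}z$, so $y=y'$. Thus the continuous map $y\mapsto p(y)$ is
injective near $p_0$. By invariance of domain, $U$ contains a neighborhood of $p_0$.
\end{proof}

\subsection{Retraction onto a complex geodesic}

We consider the weights
\[
\mu=\tfrac18(3,3,3,3,4)\quad(n=2),\qquad\quad\mu=\tfrac18(3,3,3,3,3,1)\quad(n=3).
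\]
A configuration $(z_1,\dots,z_{n+3})$ of points of $\PP$ is called \emph{stable} if each
set of coinciding points has total weight less than one. The weights add up to $2$, and
no partial sum equals $1$. Hence the stable configurations modulo $PGL(2,\C)$ form a
compact complex manifold $Q$ of dimension $n$. The numbers
$k_{ij}:=(1-\mu_i-\mu_j)^{-1}$ $(i\ne j)$ are positive integers, and $k_{ij}=4$ for
$i,j\le4$.

\begin{fact}[{Deligne--Mostow \cite[Theorems 10.19 and 11.4]{DM}}]\label{fact:DM}
There are a cocompact lattice $\Gamma_\mu$ of $SU(n,1)$ and an isomorphism
$\Gamma_\mu\backslash Y\simeq Q$ of complex spaces. The quotient map $\varpi:Y\to Q$ is
ramified with index $k_{ij}$ along the divisor $\{z_i=z_j\}$, and is unramified outside
these divisors.
\end{fact}

The next proposition is an instance of the forgetful maps studied by Deraux
\cite{Der}, the first examples of which are due to Livn\'e \cite{Liv}. We include a
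proof in the form that we need.

\begin{proposition}\label{prop:retr}
One can identify $D$ with a complex geodesic of $Y$ in such a way that there exist a
homomorphism $\theta:\Gamma_\mu\to\Delta$ and a $\theta$-equivariant map $\Phi:Y\to D$
with the following properties.
\begin{enumerate}
\item[{\rm(1)}] $\Phi$ is $1$-Lipschitz, and is the identity on $D$.
\item[{\rm(2)}] $\theta$ maps the stabilizer of $D$ in $\Gamma_\mu$ onto $\Delta$,
with finite kernel.
\end{enumerate}
\end{proposition}

\begin{proof}
No three of $z_1,\dots,z_4$ coincide in a stable configuration, so their cross-ratio is
a holomorphic map $\zeta:Q\to\PP$. Its fibers over $0,1,\infty$ are unions of divisors
$\{z_i=z_j\}$ with $i,j\le4$. By Fact \ref{fact:DM}, all the multiplicities in the
corresponding fibers of $\zeta\circ\varpi$ are divisible by $4$.

Let $J:D\to\Delta\backslash D=\PP$ be the quotient map, which is ramified with index $4$
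over $0,1,\infty$. Taking fourth roots, we can lift $\zeta\circ\varpi$ through $J$ near
each point of $Y$. The germs of these lifts form a principal $\Delta$-covering of $Y$,
and this covering is trivial because $Y$ is simply connected. We obtain a holomorphic
map $\Phi:Y\to D$ with $J\circ\Phi=\zeta\circ\varpi$. It is equivariant under a
homomorphism $\theta:\Gamma_\mu\to\Delta$. Both spaces have holomorphic sectional
curvature $-4$, so $\Phi$ is $1$-Lipschitz by the Schwarz--Pick lemma.

Consider the curve $S:=\{z_4=\dots=z_{n+3}\}$ in $Q$. The merged point has weight $7/8$,
so it differs from $z_1,z_2,z_3$, and $\zeta$ restricts to an isomorphism
$S\simeq\PP$.

Near a point of $S$, we use $\zeta$ and the differences $z_j-z_4$ $(j\ge5)$ as
coordinates, after normalizing by $PGL(2,\C)$. The branch divisors through this point
are of two kinds. Those of the first kind are the $\{z_i=z_j\}$ with $i,j\ge4$, and
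involve only the differences. The second kind is a level set of $\zeta$ with index $4$,
and occurs exactly when $\zeta\in\{0,1,\infty\}$. Locally, $\varpi$ is the universal
branched covering with these indices, so it is a product of two coverings. It follows
that $\varpi^{-1}(S)$ is smooth, and that $\zeta\circ\varpi:\varpi^{-1}(S)\to\PP$ is
ramified with index $4$ over $0,1,\infty$ and nowhere else.

Let $D_0$ be a component of $\varpi^{-1}(S)$. The preimage of a branch divisor is a
union of fixed sets of complex reflections. Hence $D_0$ is an intersection of totally
geodesic complex hypersurfaces, and so it is a complex geodesic. In particular $D_0$ is
simply connected. Therefore $D_0\to\PP$ is the universal branched covering of type
$(4,4,4)$, and $\Phi:D_0\to D$ is biholomorphic, hence isometric. We identify $D_0$ with
$D$ by this map, and (1) follows.

The stabilizer of $D_0$ in $\Gamma_\mu$ is transitive on the fibers of $D_0\to S$, so
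$\theta$ maps it onto $\Delta$. The kernel fixes $D_0$ pointwise, and is therefore
finite.
\end{proof}

\subsection{Proof of Theorem \ref{thm:A}}

We apply Theorem \ref{thm:C} with $G_1=G_0$. By Selberg's lemma, $\theta^{-1}(\Pi)$ has
a torsion-free subgroup $\Gamma$ of finite index. We set
\[
\rho_t:=\psi_t\circ\theta|_\Gamma .
\]

(1) By Proposition \ref{prop:retr} (1), we have
$d(x_0,\theta(\gamma)x_0)\le d(x_0,\gamma x_0)$ for all $\gamma\in\Gamma$. Hence Theorem
\ref{thm:C} (2) shows that $\rho_t$ satisfies \eqref{eqn:dom}, uniformly for $t$ in any
compact subset of $(-t_*,t_*)$. The assertion follows from Fact \ref{fact:cocpt} and
Lemma \ref{lem:dom}.

(2) Fix $t\in(r,t_*)$, and put
\[
\Lambda':=\{\gamma\in\Gamma:\gamma D=D,\ \theta(\gamma)\in\Lambda\}.
\]
By Proposition \ref{prop:retr}, the homomorphism $\theta$ identifies $\Lambda'$,
together with its action on $D$, with a subgroup of finite index in $\Lambda$. Let
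$\rho$ be sufficiently close to $\rho_t$. Then $\rho$ is dominated by Lemma
\ref{lem:dom} (2), so $\Gamma_\rho\backslash X$ is a compact Clifford--Klein form.
Moreover, $(\Lambda',\rho|_{\Lambda'})$ has a taut net by Theorem \ref{thm:C} (3).

Suppose that $\Gamma'_\rho$ preserves a geometric fibration of class $C^0$, for some
subgroup $\Gamma'$ of finite index in $\Gamma$. Proposition \ref{prop:contr}, applied to
$\Gamma'$, gives a $1$-Lipschitz map $f:Y\to Y$. Its restriction to $D$ is
$\rho$-equivariant under $\Lambda'\cap\Gamma'$. This contradicts Proposition
\ref{prop:net}.

(3) The pairs that generate a Zariski dense subgroup of $G_0$ are dense in
$G_0\times G_0$. Indeed, the powers of a generic first element are Zariski dense in a
maximal torus. Only finitely many proper subalgebras of the complexified Lie algebra
contain its Cartan subalgebra, and a generic second element normalizes none of them.

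Since $\Lambda$ is free of rank two, there is therefore $\psi\in\Hom(\Lambda,G_0)$ with
Zariski dense image, arbitrarily close to $\psi_t|_\Lambda$. Put
$\rho=\psi\circ\varepsilon\circ\theta|_\Gamma$. The image of $\rho$ has finite index in
that of $\psi$, so it is Zariski dense. By the Borel density theorem, $\Gamma$ is
Zariski dense as well. Hence the Lie algebra of the Zariski closure of $\Gamma_\rho$
projects onto both simple factors of the Lie algebra of $G$.

The kernel of $\rho$ is infinite, because $\rho$ factors through a free group and
$\Gamma$ is torsion-free of cohomological dimension $2n$. So this Lie algebra meets the
first factor in a nonzero ideal. It is therefore the whole Lie algebra of $G$, and
Theorem \ref{thm:A} is proved. \qed

\section{Products of two groups of real rank one}\label{sec:prod}

In this section $G_0=G_1\times SU(1,1)$ and $Y=Y_1\times D$. We let a lattice in each
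factor act on the other factor by right multiplication. This replaces the retraction of
Section \ref{sec:ball}.

\subsection{Construction of the compact forms}

By Millson \cite{Mil} for $SO_0(n,1)$ and Kazhdan \cite{Kaz} for $SU(n,1)$, the group
$G_1$ has a torsion-free cocompact lattice $\Gamma_1$ with a nonzero homomorphism
$\chi:\Gamma_1\to\R$. Let $\ell(\gamma)$ be the translation length of $\gamma$ in $Y_1$.
Since $\Gamma_1$ is cocompact, $|\chi|$ is bounded by a multiple of $\ell$. We rescale
$\chi$ so that
\begin{equation}\label{eqn:chi}
\sup_{\gamma\ne1}\ \chi(\gamma)/\ell(\gamma)=1 .
\end{equation}
Let $(T_s)_{s\in\R}$ be a one-parameter subgroup of $SU(1,1)$ which translates a
geodesic of $D$ at unit speed.

We apply Theorem \ref{thm:C} to $G_1$, and fix $t\in(r,t_*)$. Let $\Gamma_2$ be a
torsion-free subgroup of finite index in the preimage of $\Pi$ in $SU(1,1)$, and identify
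$\Gamma_2$ with its image in $\Pi$. We set $\Gamma:=\Gamma_1\times\Gamma_2$ and
\[
\rho^{(\lambda)}(\gamma_1,\gamma_2):=
\bigl(\psi_{\lambda t}(\gamma_2),\ T_{\lambda\chi(\gamma_1)}\bigr)
\quad(0\le\lambda\le1),\qquad\quad\rho:=\rho^{(1)} .
\]
The homomorphism $\rho^{(0)}$ is trivial.

\begin{proof}[Proof of Theorem \ref{thm:B} {\rm(1)}]
Suppose that $(\gamma_1,\gamma_2)$ takes some point of a given compact subset of
$X\times[0,1]$ into this subset. Put $d_1=d(o,\gamma_1o)$ and $d_2=d(x_0,\gamma_2x_0)$.
We apply \eqref{eqn:return} in each factor. In view of Theorem \ref{thm:C} (2) and
\eqref{eqn:chi}, we obtain
\[
d_1\le c\,d_2+R,\qquad\quad d_2\le|\chi(\gamma_1)|+R\le d_1+R,
\]
where $c<1$ and $R$ depends only on the compact set. Thus $d_1$ and $d_2$ are bounded,
and $\Gamma$ acts properly on $X\times[0,1]$. We conclude by Fact \ref{fact:cocpt} and
Lemma \ref{lem:dom} (3).
\end{proof}

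\subsection{Contractions for a variable product metric}

For a pair $a=(a_1,a_2)$ of positive numbers, we define a norm on the tangent spaces of
$Y=Y_1\times D$ by $\|(\xi_1,\xi_2)\|_a^2:=a_1|\xi_1|^2+a_2|\xi_2|^2$.

\begin{fact}[{Calabi \cite{Cal}}]\label{fact:Cal}
If two quadratic forms on a real vector space of finite dimension at least three have no
common zero other than the origin, then some linear combination of them is positive
definite.
\end{fact}

\begin{proposition}\label{prop:var}
Let $\Gamma'$ have finite index in $\Gamma$, and suppose that $\Gamma'_\rho$ preserves a
geometric fibration $\pi$ of class $C^1$. Then there is a $C^1$ map $f:Y\to Y$ which is
$\rho$-equivariant under $\Gamma'$ and has the following property. For every $p\in Y$
there is a pair $a$ of positive numbers, depending on $p$, such that
$\|df_p(\xi)\|_a\le\|\xi\|_a$ for all $\xi\in T_pY$.
\end{proposition}

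\begin{proof}
We first show that $\cM=\pi(X)$ is a manifold. Write $\pi(x)=(p(x),q(x))$ and
differentiate the identity $x\,q(x)=p(x)$. Since $x\mapsto xq$ is a submersion for fixed
$q$, the linear map
\begin{equation}\label{eqn:trans}
d\pi(T_xX)\to T_{p(x)}Y,\qquad(\xi,\eta)\mapsto\xi-x_*\eta
\end{equation}
is surjective. On the other hand, $\pi$ is constant on a submanifold of codimension
$\dim Y$ through $x$. Hence $\pi$ has constant rank $\dim Y$, and \eqref{eqn:trans} is
an isomorphism.

The map $x\mapsto(x,\pi(x))$ identifies $X$ with the restriction to $\cM$ of the fiber
bundle $\{(x,m):x\in F(m)\}\to Y\times Y$. So $\pi:X\to\cM$ is an open map. By the
constant rank theorem, $\cM$ is a connected $C^1$ submanifold of dimension $\dim Y$.
The group $\Gamma'_\rho$ acts cocompactly on it.

Fix $m\in\cM$, and consider on $T_m\cM$ the two quadratic forms
\[
Q_i(\xi,\eta):=|\xi_i|^2-|\eta_i|^2\qquad(i=1,2).
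\]
Suppose that both vanish at $(\xi,\eta)$. Each factor of $G_0$ is transitive on the unit
tangent bundle of its symmetric space, so there is $x\in F(m)$ with $x_*\eta=\xi$.
Since \eqref{eqn:trans} is injective, we get $(\xi,\eta)=0$.

By Fact \ref{fact:Cal}, the convex set of $(a_1,a_2)\in\R^2$ such that $a_1Q_1+a_2Q_2$
is positive definite on $T_m\cM$ is nonempty. It does not meet the coordinate axes,
because $\dim\cM$ exceeds both $\dim Y_1$ and $\dim D$. Hence the signs of $a_1$ and
$a_2$ are determined by $m$. They are locally constant, and so constant on $\cM$.

Write the points of $\cM$ as $((p_1,p_2),(q_1,q_2))$. Define $\nu:\cM\to Y_1\times D$ by
taking its $i$-th component to be $p_i$ if $a_i>0$, and $q_i$ if $a_i<0$. The form
$a_1Q_1+a_2Q_2$ is nonpositive on the kernel of $d\nu$, so $\nu$ is a local
diffeomorphism. The metric pulled back by $\nu$ is invariant under the cocompact group
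$\Gamma'_\rho$, hence complete. Therefore $\nu$ is a covering map, and so a
diffeomorphism.

Consequently no nontrivial element of $\Gamma'$ acts trivially on the target of $\nu$.
For the signs $(-,+)$, $(+,-)$ and $(-,-)$, however, the infinite groups
$\Gamma'\cap\Gamma_1$, $\Gamma'\cap\Gamma_2$ and $\Gamma'\cap\ker\chi$, respectively,
act trivially on it. Thus both signs are positive, and $\cM$ is the graph of an
equivariant $C^1$ map $f:p\mapsto q$. The inequality for $df$ expresses the positivity
of $a_1Q_1+a_2Q_2$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:B} (2)}

Suppose that such a fibration exists, and let $f=(f_1,f_2)$ be given by Proposition
\ref{prop:var}. We may assume that $\Gamma'=\Gamma_1'\times\Gamma_2'$. The ratio
$a_1/a_2$ varies from point to point, so we use a determinant, which does not depend on
this ratio.

By Theorem \ref{thm:C} (3), there is a taut net $(\cT,\iota,\sigma,\kappa)$ for
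$\Lambda':=\Lambda\cap\Gamma_2'$ and $\psi_t$. Put $v:=\min_ev_e>1$. By \eqref{eqn:chi}
there is $\gamma\in\Gamma_1$ with
\begin{equation}\label{eqn:gamma}
v\,\chi(\gamma)>\ell(\gamma)=:\ell .
\end{equation}
After replacing $\gamma$ by a power, we may assume $\gamma\in\Gamma_1'$. Parametrize its
axis by arclength as $y(s)$, so that $\gamma y(s)=y(s+\ell)$.

Let $\beta:D\to\R$ be the orthogonal projection onto the axis of $(T_s)$. It is smooth
and $1$-Lipschitz, and $\beta\circ T_s=\beta+s$. On $\R\times\cT$ we define
\[
h(s,u):=f_1(y(s),\iota(u))\in Y_1,\qquad\quad
B_0(s,u):=\beta\bigl(f_2(y(s),\iota(u))\bigr)\in\R .
\]
The map $h$ has period $\ell$ in $s$, and is $\psi_t$-equivariant under $\Lambda'$. The
function $B_0$ is $\Lambda'$-invariant, and satisfies
$B_0(s+\ell,u)=B_0(s,u)+\chi(\gamma)$.

For an oriented edge $e$, we define a $C^1$ function on $\R\times e$ by
$A_e(s,u):=\alpha_e(u,h(s,u))$. Let $\omega$ be the differential of $\alpha_e(u,\cdot)$
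at $h(s,u)$. By Lemma \ref{lem:alpha} (1) and (2), we have $|\omega|\le1$ and
\begin{equation}\label{eqn:dA}
\partial_sA_e=\omega(\partial_sh),\qquad\quad\partial_uA_e\le\omega(\partial_uh)-v .
\end{equation}
By Proposition \ref{prop:var}, the matrix
\begin{equation}\label{eqn:mat}
\begin{pmatrix}\omega(\partial_sh)&\omega(\partial_uh)\\
\partial_sB_0&\partial_uB_0\end{pmatrix}
\end{equation}
has operator norm at most one after conjugation by
$\operatorname{diag}(\sqrt{a_1},\sqrt{a_2})$. Hence its diagonal entries and its
determinant have absolute value at most one.

In order to use the inequality in \eqref{eqn:dA}, we replace $B_0$ by a function which
is nondecreasing in $s$, namely
\[
B(s,u):=\sup_{s'\ge0}B_0(s-s',u).
\]
The supremum is finite because $\chi(\gamma)>0$. The function $B$ is Lipschitz and
$\Lambda'$-invariant. It is $1$-Lipschitz in $u$, and satisfies
$B(s+\ell,u)=B(s,u)+\chi(\gamma)$. We claim that
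\begin{equation}\label{eqn:jac}
\omega(\partial_uh)\,\partial_sB-\omega(\partial_sh)\,\partial_uB\le1
\qquad\text{almost everywhere.}
\end{equation}
At almost every point of the set $\{B=B_0\}$ we have $dB=dB_0$, and \eqref{eqn:jac}
follows from the bound for the determinant of \eqref{eqn:mat}. On the open set
$\{B>B_0\}$, the function $B$ is locally independent of $s$. There \eqref{eqn:jac}
follows from $|\omega(\partial_sh)|\le1$ and $|\partial_uB|\le1$. This proves the claim.

Since $\partial_sB\ge0$, we deduce from \eqref{eqn:dA} and \eqref{eqn:jac} that
\[
\partial_uA_e\,\partial_sB-\partial_sA_e\,\partial_uB\ \le\ 1-v\,\partial_sB
\qquad\text{almost everywhere.}
\]
We integrate this over the cylinder $(\R/\ell\mathbb{Z})\times e$, and apply Stokes'
formula to the form $A_e\,dB$. The formula is valid for Lipschitz $B$, as one sees by
mollifying $B$ in the variable $s$. The result is
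\[
\Bigl[\int_0^\ell A_e(s,u)\,\partial_sB(s,u)\,ds\Bigr]_{u=e^-}^{u=e^+}
\ \le\ |e|\,\bigl(\ell-v\chi(\gamma)\bigr).
\]
Multiply by $\kappa_e$ and sum over the edges modulo $\Lambda'$. At a vertex $z$, the
functions $h(\cdot,z)$ and $B(\cdot,z)$ are common to all the adjacent edges. Hence the
left-hand sides cancel by \eqref{eqn:bal}, exactly as in Lemma \ref{lem:alpha} (3).
We obtain $\ell\ge v\chi(\gamma)$, which contradicts \eqref{eqn:gamma}. Thus Theorem
\ref{thm:B} is proved. \qed

\begin{thebibliography}{99}

\bibitem{Cal}
E. Calabi, \textit{Linear systems of real quadratic forms},
Proc. Amer. Math. Soc. \textbf{15} (1964), pp.~844--846.

\bibitem{DGK}
J. Danciger, F. Gu\'eritaud, F. Kassel,
\textit{Proper affine actions for right-angled Coxeter groups},
Duke Math. J. \textbf{169} (2020), pp.~2231--2280.

\bibitem{DM}
P. Deligne, G. D. Mostow,
\textit{Monodromy of hypergeometric functions and non-lattice integral monodromy},
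Publ. Math. IH\'ES \textbf{63} (1986), pp.~5--89.

\bibitem{Der}
M. Deraux, \textit{Forgetful maps between Deligne--Mostow ball quotients},
Geom. Dedicata \textbf{150} (2011), pp.~377--389.

\bibitem{GGKW}
F. Gu\'eritaud, O. Guichard, F. Kassel, A. Wienhard,
\textit{Anosov representations and proper actions},
Geom. Topol. \textbf{21} (2017), pp.~485--584.

\bibitem{GK}
F. Gu\'eritaud, F. Kassel,
\textit{Maximally stretched laminations on geometrically finite hyperbolic manifolds},
Geom. Topol. \textbf{21} (2017), pp.~693--840.

\bibitem{Kas}
F. Kassel, \textit{Quotients compacts d'espaces homog\`enes r\'eels ou $p$-adiques},
Ph.D. thesis, Universit\'e Paris-Sud, 2009.

\bibitem{KK}
F. Kassel, T. Kobayashi,
\textit{Spectral analysis on standard locally homogeneous spaces}, arXiv:1912.12601.

\bibitem{KMT}
F. Kassel, Y. Morita, N. Tholozan,
\textit{Compact quotients of homogeneous spaces and homotopy theory of sphere bundles},
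arXiv:2601.05857.

\bibitem{KT}
F. Kassel, N. Tholozan,
\textit{Sharpness of proper and cocompact actions on reductive homogeneous spaces},
arXiv:2410.08179.

\bibitem{Kaz}
D. Kazhdan, \textit{Some applications of the Weil representation},
J. Analyse Math. \textbf{32} (1977), pp.~235--248.

\bibitem{K89}
T. Kobayashi, \textit{Proper action on a homogeneous space of reductive type},
Math. Ann. \textbf{285} (1989), pp.~249--263.

\bibitem{K98}
T. Kobayashi, \textit{Deformation of compact Clifford--Klein forms of
indefinite-Riemannian homogeneous manifolds},
Math. Ann. \textbf{310} (1998), pp.~395--409.

\bibitem{K17}
T. Kobayashi, \textit{Global analysis by hidden symmetry},
in: Representation Theory, Number Theory, and Invariant Theory,
Progr. Math. \textbf{323}, Birkh\"auser, 2017, pp.~359--397.

\bibitem{LS}
U. Lang, V. Schroeder,
\textit{Kirszbraun's theorem and metric spaces of bounded curvature},
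Geom. Funct. Anal. \textbf{7} (1997), pp.~535--560.

\bibitem{Liv}
R. Livn\'e, \textit{On certain covers of the universal elliptic curve},
Ph.D. thesis, Harvard University, 1981.

\bibitem{Mil}
J. J. Millson,
\textit{On the first Betti number of a constant negatively curved manifold},
Ann. of Math. \textbf{104} (1976), pp.~235--247.

\bibitem{MST}
D. Monclair, J.-M. Schlenker, N. Tholozan,
\textit{Gromov--Thurston manifolds and anti-de Sitter geometry}, preprint, 2023.

\bibitem{Salein}
F. Salein, \textit{Vari\'et\'es anti-de Sitter de dimension $3$ exotiques},
Ann. Inst. Fourier \textbf{50} (2000), pp.~257--284.

\bibitem{Scott}
P. Scott, \textit{Subgroups of surface groups are almost geometric},
J. London Math. Soc. \textbf{17} (1978), pp.~555--565.

\bibitem{Th}
N. Tholozan, \textit{Volume and non-existence of compact Clifford--Klein forms},
arXiv:1511.09448.

\end{thebibliography}
\end{document}
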